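\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{\Large The surface term in the asymptotics of Lifshitz tails\\ and of the Wiener sausage}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine the second term in the Lifshitz asymptotics for the Laplacian among Poissonian spherical obstacles, and in the Donsker--Varadhan asymptotics for the Wiener sausage, in every dimension $d\ge2$. This term is a constant multiple of the area of the optimal ball, and the remainder is smaller by a power of the radius. We also prove that the constant is a strictly decreasing function of the size of the obstacles, and that it changes sign.
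\end{abstract}

\section{Introduction}

The bottom of the spectrum of a disordered medium is produced by large regions which happen to contain no impurities. The classical model of this effect is the Dirichlet Laplacian in the complement of
\[
O(\omega)=\bigcup_{y\in\omega}\overline{B_a(y)},
\]
where $\omega$ is a Poisson process of intensity one in $\R^d$ and $a>0$. Let $N(E)$ be its integrated density of states. A closely related quantity is the averaged probability that a Brownian particle avoids the obstacles up to time $t$. It equals
\[
Z(t)=\mathbf E\,e^{-|W_t|},
\]
where the Wiener sausage $W_t$ is the $a$-neighborhood of the path.

Let $j^2$ be the first Dirichlet eigenvalue of the unit ball. We parametrize both energy and time by a radius $R$:
\begin{equation}\label{param}
E=\frac{j^2}{R^2},\qquad t=\frac{d\,|B_R|}{2E}.
\end{equation}
Lifshitz \cite{Lif} and Kac and Luttinger \cite{KL} predicted that, as $R\to\infty$,
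\begin{equation}\label{first}
\log N(E)\sim-|B_R|,\qquad \log Z(t)\sim-\Big(1+\frac d2\Big)|B_R|.
\end{equation}
The second formula is the theorem of Donsker and Varadhan \cite{DV}, and the first is deduced from it (see \cite{PF,Sz}).

The next term is expected to come from the boundary of the ball, and thus to be of order $R^{d-1}$. Non-rigorous computations of such a correction go back to Friedberg and Luttinger \cite{FL} and to Lubensky \cite{Lub}. Removing all points from $B_{R+a}$ gives a lower bound with an error of this order. Upper bounds are harder, because one has to sum over all microscopic shapes of the boundary. Sznitman's method of enlargement of obstacles gives an error $O(R^{d-\delta})$ for some $\delta\in(0,1)$ \cite[Chapter 4]{Sz}. Estimates of this type lead to the confinement of the surviving particle in a ball, proved in \cite{Sz91,Pov} and, for the random walk, in \cite{Bol,BC}. The closest result we know is that of Ding, Fukushima, Sun and Xu \cite{DFSX}: on the lattice, the boundary of the range of the surviving walk has size at most $R^{d-1}(\log R)^C$. As far as we know, it has remained open whether the correction to \eqref{first} is $O(R^{d-1})$, and whether it converges after division by $R^{d-1}$.

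We settle both points for the model above. Denoting by $P(B_R)$ the perimeter of the ball, we show (see Theorem \ref{main}) that for all $d\ge2$ and $a>0$ there are $\tau=\tau(d,a)\in\R$ and $\kappa=\kappa(d)>0$ such that
\begin{align*}
\log N(E)&=-|B_R|+\tau P(B_R)+O(R^{d-1-\kappa}),\\
\log Z(t)&=-\Big(1+\frac d2\Big)|B_R|+\tau P(B_R)+O(R^{d-1-\kappa}).
\end{align*}
The constant $\tau$ is positive for small $a$, negative for large $a$, and vanishes for at most one value of $a$. We also obtain the almost sure second order behavior of the ground state energy in a large box.

Our approach resembles the scheme used by Goldman and Novaga \cite{GN} for volume-constrained minimizers in periodic media. They trade the constraint for a penalization, and identify the Lagrange multiplier with the derivative of the isovolumetric function. They also remove empty slices by translation, which confines the penalized problem to a box independent of the container. Here the role of the isovolumetric function is played by
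\begin{equation}\label{iso}
f(R)=-\log\PP(\lambda\le E),
\end{equation}
where $\lambda$ is the first Dirichlet eigenvalue of $\Lambda\setminus O(\omega)$ and $\Lambda=(-t/2,t/2)^d$. This is the cost of a hole with the same eigenvalue as $B_R$. The penalized problem consists in estimating $\EE e^{-t\lambda}$, and the value of $t$ in \eqref{param} is the multiplier $-\mathrm d|B_R|/\mathrm dE$. With this multiplier, a slice without obstacles near the boundary of the hole gains in energy exactly what it loses in probability. Such slices can therefore be removed, and we are left with a cell problem whose size does not depend on $R$.

Two further arguments are needed to reach the precision $o(R^{d-1})$. First, we cut the eigenfunction at a height which is a small power of $R$. The upper part is handled by the exact Faber--Krahn inequality, and the lower part splits into independent cell problems. Second, we fix the lateral boundary values in the cell at a negligible cost in entropy, so that independent copies can be glued by reflection. Reflection is a familiar way of comparing boundary conditions in deterministic problems, see for instance \cite{ACO}. We also use De Giorgi's averaging argument to choose where to cut, and we locate the hole by a quantitative Faber--Krahn inequality, as in \cite{Sz91,Bol,Pov,BC}.

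The paper is organized as follows. Section \ref{seccell} is devoted to the cell problem. In Section \ref{secup} we bound $f$ from above by a construction, and in Section \ref{secpen} we prove the matching estimate for the penalized problem. In Section \ref{secmain} we deduce the expansion and study the constant $\tau$.

\paragraph{Notation and standing assumptions.}
We fix $d\ge2$ and $a>0$. Other intensities are reduced to intensity one by scaling. Brownian motion has generator $\Delta$ and expectation $\mathbf E$, while $\PP$ and $\EE$ refer to $\omega$. A set is \emph{vacant} if it contains no point of $\omega$, and \emph{occupied} otherwise. The constants $c,C>0$ depend only on $d$ and $a$.

The auxiliary scales are powers of an integer $b$, which is always assumed large in terms of $d$ and $a$:
\begin{gather*}
M=b^{3d+5},\qquad \ell=M^{4d},\qquad s=\ell/M^2,\qquad A=\ell^{d-1},\\
T=A\,\ell^{1/2},\qquad H=\ell^{3d},\qquad S=H^{d+3}.
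\end{gather*}
In Sections \ref{secup} and \ref{secpen} we suppose that
\begin{equation}\label{range}
b^K\le R\le b^{2K},
\end{equation}
where $K=K(d)\ge2$ is a sufficiently large integer.

We denote by $\varphi_r\ge0$ the first eigenfunction of $B_r$, normalized by $|\nabla\varphi_r|=1$ on $\partial B_r$ and extended by zero. The divergence theorem and Rellich's identity give
\begin{equation}\label{ball}
\frac{j^2}{r^2}\int\varphi_r=P(B_r),\qquad
\frac{j^2}{r^2}\int\varphi_r^2=\int|\nabla\varphi_r|^2=\frac r2P(B_r).
\end{equation}
In particular $\int\varphi_R^2=t$.

For small $\theta>0$ we let $\Pi_\theta=\{x:\ x\cdot n_i\le1\ \forall i\}$, where $\{n_i\}$ is a maximal $\theta$-separated subset of the unit sphere. This polytope lies between the closed balls of radii $1$ and $1+\theta^2$. It has at most $C\theta^{1-d}$ facets, each of diameter at most $C\theta$. By convexity, the right prisms erected outwards on different facets have disjoint interiors.

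\section{The cell problem}\label{seccell}

In this section we define approximations $\tau_b$ of the constant $\tau$, and we show that they control a cell problem with free boundary conditions. We begin with two elementary lemmas.

\begin{lem}\label{poinc}
Let $U$ be a box with sides between $r$ and $5r$, where $r\ge1$. Let $u\in H^1(U)$ vanish on $U\cap B_a(y)$ for some $y\in\overline U$. Then, for every face $F$ of $U$,
\[
\int_Uu^2\le Cr^{d+2}\int_U|\nabla u|^2,\qquad
2\int_Fu\le\frac12\int_U|\nabla u|^2+Cr^{2d}.
\]
\end{lem}

\begin{proof}
Since $|U\cap B_a(y)|\ge c$, the mean $\bar u$ satisfies
\[
c\,\bar u^2\le\int_U(u-\bar u)^2\le Cr^2\int_U|\nabla u|^2.
\]
This gives the first inequality. The second follows from
$|\int_Fu|\le Cr^{d-1}|\bar u|+\int_U|\nabla u|\le Cr^d\|\nabla u\|_{L^2(U)}$.
\end{proof}

We call \emph{row} a sequence $U_1,\dots,U_{k+1}$ of disjoint bounded Borel sets, where we allow $U_{k+1}=\emptyset$. The \emph{weight} $X$ of the row is the sum of $|U_i|$ over the indices $i\le k$ for which both $U_i$ and $U_{i+1}$ are vacant.

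\begin{lem}\label{rows}
The weight of a row satisfies $\EE e^X\le\prod_{i=2}^{k+1}\big(1+ke^{-|U_i|}\big)$.
\end{lem}

\begin{proof}
Let $I\subset\{1,\dots,k\}$, and let $I'=(I+1)\setminus I$ be the set of indices which follow the maximal intervals of $I$. If $I$ is the set of indices counted in $X$, then $U_i$ is vacant for all $i\in I\cup I'$. This event therefore contributes at most $\prod_{i\in I'}e^{-|U_i|}$ to $\EE e^X$. Each $I'$ comes from at most $k^{\#I'}$ sets $I$, and we conclude by summing over $I'$.
\end{proof}

We write $x=(x',z)\in\R^{d-1}\times\R$ and call $z$ the \emph{depth}. It is to be thought of as increasing when one leaves the hole. We let $e=\nabla z$.

\begin{defn}\label{tile}
Let $Q'\subset\R^{d-1}$ be a cube with side in $[\ell/2,\ell]$ and area $A'$, and let $U=Q'\times(-T,T)$. A \emph{tile} on $U$ consists of two numbers $m,g\in\R$, an event $\G$ of positive probability for the Poisson process in $U$, and functions $\phi_\omega\in H^1(U)$, $\omega\in\G$, such that:
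\begin{itemize}
\item[(i)] no $\omega\in\G$ has a point in $\{z\le-T+a+1\}$;
\item[(ii)] $\phi_\omega=0$ on $O(\omega)\cup\{z>T-a\}$, $\phi_\omega=m$ on $\{z=-T\}$, and
\[
\int_U|\nabla\phi_\omega|^2\le(2m-g)A';
\]
\item[(iii)] all the functions $\phi_\omega$ coincide within distance $a$ of $\partial Q'\times(-T,T)$.
\end{itemize}
The \emph{value} of the tile is $g+\frac1{A'}\log\PP(\G)$. We let $\tau_b$ be the supremum of the values of all tiles.
\end{defn}

By (ii) and the Cauchy--Schwarz inequality we have $g\le2m-m^2/(2T)\le2T$. On the other hand, the choice $\G=\{\emptyset\}$, $\phi=(T-a-z)_+$, $m=g=2T-a$ gives a tile of value $-a$. Hence
\begin{equation}\label{trivial}
-a\le\tau_b\le2T,
\end{equation}
and every tile of value at least $-a-1$ satisfies
\begin{equation}\label{tilebound}
|m|+|g|+\frac1{A'}|\log\PP(\G)|\le CT.
\end{equation}

We now introduce the problem with free boundary conditions. Let $Q=(0,\ell)^{d-1}$ and $\mathcal C=Q\times(-T,H)$. Let $\omega$ be a Poisson process in $Q\times(0,H)$, and let $\mathcal O$ be the event that it has a point of depth less than $b$. On $\mathcal O$ we set
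\[
Y(\omega)=\sup\Big\{2\int_{\{z=-T\}}u-\int_{\mathcal C}|\nabla u|^2:\ u\in H^1(\mathcal C),\ u=0\text{ on }O(\omega)\Big\}-AT.
\]
By the Poincar\'e inequality the supremum is attained at a unique function $u_\omega$. It is nonnegative and depends measurably on $\omega$.

\begin{prop}\label{cell}
We have $\ \log\EE[e^Y;\mathcal O]\le(\tau_b+C/b)A$.
\end{prop}

\begin{proof}
We divide $\mathcal C$ into cubes of side $b$. The cubes with a given projection on $Q$ form a \emph{pillar}, and those with a given depth form a \emph{layer}.

\medskip
\noindent{\em Step 1. A priori estimates.}
We integrate $-|\nabla u|^2\le1+2\partial_zu$ over $\{z<0\}$ and apply Lemma \ref{poinc} in $Q\times(0,\ell)$. This gives $Y\le C\ell^{2d}$, while $u=0$ gives $Y\ge-AT$. The event that some pillar is vacant has probability at most $Ae^{-H}$, so it contributes at most $e^{-H/2}$ to $\EE[e^Y;\mathcal O]$.

Suppose that no pillar is vacant. Let $h_p\ge0$ be the depth at which the first occupied cube of the pillar $p$ begins, and set
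\[
\Omega=\bigcup_p\big(p\cap\{z<h_p\}\big),\qquad
D(u,F)=\int_F|\nabla u+\one_\Omega\,e|^2\quad\text{for }F\subset\mathcal C.
\]
Expanding the square, we find that for every $u\in H^1(p)$
\begin{equation}\label{identity}
\begin{split}
\Gamma_p(u)&:=2\int_{p\cap\{z=-T\}}u-\int_p|\nabla u|^2-b^{d-1}T\\
&\phantom{:}=b^{d-1}h_p-D(u,p)+2\int_{p\cap\{z=h_p\}}u.
\end{split}
\end{equation}
If $u=0$ on $O(\omega)$, Lemma \ref{poinc} in the first occupied cube yields
\begin{equation}\label{pillar}
\Gamma_p(u)\le b^{d-1}h_p-\tfrac12D(u,p)+Cb^{2d}.
\end{equation}
Letting $V=\sum_pb^{d-1}h_p$, we get
\[
Y\le V-\tfrac12D(u_\omega,\mathcal C)+Cb^{d+1}A.
\]

Let $n$ be the number of vacant cubes outside $\Omega$. A given family $(h_p)$ has probability at most $e^{-V}$, and there are at most $H^{A/b^{d-1}}$ such families. Given $(h_p)$, the cubes deeper than the first occupied ones are vacant independently with probability $e^{-b^d}$, and there are at most $b^C$ of them. Hence the expectation of $e^{V+n/2}$, on the event that no pillar is vacant, is at most $e^A$.

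Let $\mathcal O'\subset\mathcal O$ be the event that no pillar is vacant and
\begin{equation}\label{apriori}
D(u_\omega,\mathcal C)+n\le b^{d+2}A.
\end{equation}
The previous estimates show that $\EE[e^Y;\mathcal O\setminus\mathcal O']\le e^{-aA}$. By \eqref{trivial}, it remains to bound the contribution of $\mathcal O'$.

We record one more estimate. Call \emph{wall} a face parallel to $e$ which separates a cube $q\subset\Omega$ from a cube $q'\not\subset\Omega$. By the trace and Poincar\'e inequalities, the squared $L^2$ distances on the wall of $u+z$ and of $u$ from the constants are at most $CbD(u,q)$ and $CbD(u,q')$ respectively. The squared distance of $z$ from the constants is $b^{d+1}/12$. Thus, for every $u\in H^1$ and every wall,
\begin{equation}\label{wall}
D(u,q\cup q')\ge c.
\end{equation}

\medskip
\noindent{\em Step 2. Boundary values at the two ends.}
Let $\omega\in\mathcal O'$. Since $\min_ph_p=0$, every layer between the depths $0$ and $\max_ph_p$ contains a wall. By \eqref{apriori} and \eqref{wall} we obtain
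\[
\max_ph_p\le Cb^{d+3}A\le T/4.
\]
At most $n$ layers in $\{T/4<z<T/2\}$ contain a vacant cube. Among the others there is one in which $\int|\nabla u_\omega|^2\le Cb^{d+3}A/T$. We multiply $u_\omega$ by a function of $z$ which decreases linearly from $1$ to $0$ across this layer. By Lemma \ref{poinc}, this increases $D$ by at most $Cb^{2d+5}\ell^{-1/2}\le1$.

Next we divide $Q\times(-T,0)$ into $T/\ell\ge\ell^{1/2}$ cubes of side $\ell$. In one of them $D\le b^{d+2}A\ell^{-1/2}$. Let $m'$ be an integer nearest to the mean of $u_\omega+z$ on that cube. We replace $u_\omega$ by $m'-z$ at smaller depths, and we interpolate between the two functions across the cube with a cut-off linear in $z$. By the Poincar\'e inequality, this increases $D$ by at most
\[
C\big(b^{d+2}A\ell^{-1/2}+\ell^{d-2}\big)\le A/b.
\]

Call $v_\omega$ the resulting function. It vanishes on $O(\omega)\cup\{z\ge T/2\}$, it is nonnegative for $z\ge0$, and it equals the integer $m=m'+T$ on $\{z=-T\}$. The traces at the depths $h_p$ have not changed, so \eqref{identity} gives
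\begin{equation}\label{vomega}
\sum_p\Gamma_p(v_\omega)\ge Y-2A/b,\qquad D(v_\omega,\mathcal C)+n\le2b^{d+2}A.
\end{equation}
Notice also that $|m|+\|v_\omega\|_{L^2}\le b^C$, by \eqref{apriori} and the Poincar\'e inequality in $\mathcal C$.

\medskip
\noindent{\em Step 3. Choice of a class of configurations.}
Let $Q_i=(is,\ell-is)^{d-1}$ and consider the disjoint frames
\[
F_i=(Q_i\setminus Q_{i+1})\times(-T,T),\qquad 0\le i<M.
\]
The area of $Q\setminus Q_M$ is at most $CA/M$. By \eqref{vomega} there is a first index $i$ for which both $D(v_\omega,F_i)$ and the number of vacant cubes in $F_i\setminus\Omega$ are at most $2b^{d+2}A/M$. We classify the configurations of $\mathcal O'$ according to the following data:
\begin{itemize}
\item the integers $i$, $m$ and $y=\lfloor Y\rfloor$;
\item the numbers $h_p$ for the pillars over $Q\setminus Q_{i+1}$;
\item the set of vacant cubes in $F_i\setminus\Omega$;
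\item the integer part of $T$ times the mean of $v_\omega$, on each of the cubes of side $s$ which compose $F_i$.
\end{itemize}
The number of cubes of side $s$ in $F_i$ is at most $C(T/s)(\ell/s)^{d-2}\le CA/M^2$. The data thus consist of at most $Cb^{d+2}A/M$ entries, each with at most $b^C$ possible values. So there are at most $e^{A/b}$ classes, and one of them, say $\G_0$, satisfies
\begin{equation}\label{class}
\log\EE[e^Y;\mathcal O']\le y+\log\PP(\G_0)+2A/b.
\end{equation}
We may assume that $\PP(\G_0)>0$.

\medskip
\noindent{\em Step 4. Lateral boundary values.}
Fix $\omega_*\in\G_0$ and write $v_*=v_{\omega_*}$, $F=F_i$ and $U=Q_i\times(-T,T)$. The set $\Omega\cap F$ and the union $J$ of the occupied cubes of $F$ are the same for all $\omega\in\G_0$. Let
\[
\zeta=\min\{1,(\dist(\cdot,J)-a)_+\}.
\]
Let $\chi=\chi(x')\in[0,1]$ be equal to $1$ within distance $s/3$ of $Q_{i+1}$ and to $0$ within distance $s/3$ of $\partial Q_i$, with $|\nabla\chi|\le C/s$. For $\omega\in\G_0$ we define on $U$
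\[
\phi_\omega=\chi v_\omega+(1-\chi)\zeta v_*.
\]
This function vanishes on $O(\omega\cap U)\cup\{z\ge T/2\}$, equals $m$ on $\{z=-T\}$ and is nonnegative for $z\ge0$. Within distance $s/3$ of the lateral boundary it does not depend on $\omega$. We extend it by zero for $z\ge T$, and we claim that
\begin{equation}\label{frame}
D(\phi_\omega,F)\le CA/b.
\end{equation}

Indeed, $\nabla\phi_\omega+\one_\Omega e$ is equal to
\[
\chi(\nabla v_\omega+\one_\Omega e)+(1-\chi)(\nabla v_*+\one_\Omega e)
+(v_\omega-v_*)\nabla\chi-\nabla\big((1-\chi)(1-\zeta)v_*\big).
\]
The first two terms have squared norm in $L^2(F)$ at most $Cb^{d+2}A/M$, and the same bound holds for $\nabla(v_\omega-v_*)$. The means of $v_\omega-v_*$ on the cubes of side $s$ are at most $1/T$ in absolute value. The Poincar\'e inequality on these cubes then gives the same bound for the third term.

For the last term, consider the cubes $q\subset J$ within distance $a+1$ of $\{\chi<1\}$. Let $q^+$ be the intersection with $U$ of the concentric cube of side $3b$, and let $J^+\subset F$ be the union of the boxes $q^+$. The last term vanishes outside $J^+$. By Lemma \ref{poinc} its squared norm is at most
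\[
Cb^{d+2}\int_{J^+}|\nabla v_*|^2\le Cb^{d+2}\big(D(v_*,F)+|J^+\cap\Omega|\big).
\]
If $q^+$ contains a cube of $\Omega$, then it contains two adjacent cubes separated either by a wall or by one of the faces $p\cap\{z=h_p\}$. By \eqref{wall} we get
\[
|J^+\cap\Omega|\le Cb^d\big(D(v_*,F)+A/M\big).
\]
Altogether $D(\phi_\omega,F)\le Cb^{3d+4}A/M$, which is \eqref{frame}.

\medskip
\noindent{\em Step 5. Construction of a tile.}
Let $A'$ be the area of $Q_i$, and let $V_0$ be the sum of $b^{d-1}h_p$ over the pillars outside $Q_i$. The number $V_0$ is constant on $\G_0$. Over $Q_{i+1}$ we have $\phi_\omega=v_\omega$. Over $Q_i\setminus Q_{i+1}$, identity \eqref{identity} gives $\Gamma_p(\phi_\omega)\ge b^{d-1}h_p-D(\phi_\omega,p)$. Applying \eqref{pillar} to $v_\omega$ over $Q\setminus Q_{i+1}$, and using \eqref{vomega} and \eqref{frame}, we obtain
\begin{equation}\label{gain}
2mA'-\int_U|\nabla\phi_\omega|^2\ge A'T+y-V_0-CA/b.
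\end{equation}

Write $\omega=\omega'\cup\omega''$, where $\omega'=\omega\cap U$. On $\G_0$, the configuration $\omega''$ avoids a fixed subset of $(Q\times(0,H))\setminus U$ of volume $V_0$. By Fubini's theorem we can fix $\omega''$ so that the section $\G=\{\omega':\ \omega'\cup\omega''\in\G_0\}$ has probability at least $e^{V_0}\PP(\G_0)$. When $\G$ is regarded as an event for the Poisson process in the whole of $U$, its probability is multiplied by $e^{-A'T}$.

The event $\G$ and the functions $\phi_{\omega'\cup\omega''}$ form a tile, with $gA'$ equal to the right-hand side of \eqref{gain}. The terms $V_0$ and $A'T$ cancel in its value, so that
\[
y+\log\PP(\G_0)-CA/b\le\tau_bA'\le\tau_bA+CA/M,
\]
where we used $\tau_b\ge-a$. Together with \eqref{class}, this ends the proof.
\end{proof}

\section{Upper bound on the isovolumetric function}\label{secup}

We now build a hole by covering the boundary of a vacant polytope with reflected copies of a tile.

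\begin{prop}\label{upper}
If \eqref{range} holds, then $f(R)\le|B_R|-(\tau_b-C/b)P(B_R)$.
\end{prop}

\begin{proof}
Take a tile of value at least $\tau_b-1/b$, so that \eqref{tilebound} holds. Let
\[
r=R-g+1/b,\qquad\theta=R^{-2/3},\qquad\Pi=r\Pi_\theta.
\]
In the hyperplane of each facet of $\Pi$ we draw a grid of cubes congruent to $Q'$, and we keep those contained in the facet. On each of them we place a copy of $U$ pointing outwards, with its face $\{z=-T\}$ on the facet. We do this so that adjacent copies are mirror images of each other. On each facet, the identifications with $U$ are then restrictions of a single $1$-Lipschitz folding map $\pi$.

The points of $\partial\Pi$ within distance $C\ell$ of the boundary of their facet have total area at most $C\ell R^{d-2}/\theta=C\ell R^{d-4/3}$. Hence the copies cover an area $P(B_r)+O(\ell R^{d-4/3})$. We also have $|\Pi|\le|B_r|+CR^{d-4/3}$.

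Consider the event that the configuration in each copy belongs to $\G$, and that the set $\{\dist(\cdot,\Pi)\le a+1\}$ has no point of $\omega$ outside the copies. By independence and \eqref{tilebound}, the logarithm of its probability is at least
\begin{equation}\label{proba}
-|B_r|+\frac{P(B_r)}{A'}\log\PP(\G)-CT^2R^{d-4/3}\ge-|B_R|+\Big(\tau_b-\frac Cb\Big)P(B_R),
\end{equation}
provided $K$ is large. It remains to show that $\lambda\le E$ on this event.

In the $k$-th copy let $\Phi_0=\phi_{\omega_k}\circ\pi$, where $\omega_k\in\G$ is the image under $\pi$ of the configuration in that copy. By (iii), the traces agree on the common faces of adjacent copies. Moreover, $\Phi_0$ vanishes on the obstacles centered in any copy over the same facet. To see this, let $x$ lie in the $k$-th copy and let $|x-y|\le a$, where $y\in\omega$ lies in the $k'$-th copy and $k'\ne k$. Then $\pi(x)$ is within distance $a$ of the lateral boundary of $U$, and $|\pi(x)-\pi(y)|\le a$. Thus $\Phi_0(x)=\phi_{\omega_{k'}}(\pi(x))=0$.

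We extend $\Phi_0$ by zero outside the copies. In the prism over a facet, let $\delta(x)$ be the distance from the projection of $x$ to the uncovered part of the hyperplane of that facet, and set $\chi=\min\{1,(\delta-a)_+\}$. Outside the prisms we set $\chi=0$. We define
\[
\Phi=\begin{cases}
m+\varphi_r&\text{in }\Pi,\\
\chi\Phi_0+(1-\chi)\,m\,(1-\dist(\cdot,\Pi))_+&\text{outside }\Pi.
\end{cases}
\]
By (i), no obstacle comes within distance $1$ of $\Pi$. By (ii) and the choice of $\chi$, the function $\chi\Phi_0$ vanishes on all obstacles. Hence $\Phi\in H^1_0(\Lambda)$ and $\Phi=0$ on $O(\omega)$.

In each copy we have $\int\Phi_0^2\le CT^2\int|\nabla\Phi_0|^2\le CT^3A'$. The region outside $\Pi$ where $\chi\ne1$ therefore carries an energy at most $CT^4R^{d-4/3}$. From (ii) and \eqref{ball} we get
\[
\int|\nabla\Phi|^2\le P(B_r)\Big(\frac r2+2m-g+CT^4R^{-1/3}\Big),\qquad
\frac{j^2}{r^2}\int\Phi^2\ge P(B_r)\Big(\frac r2+2m\Big).
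\]
For $K$ large it follows that
\[
\lambda\le\frac{j^2}{r^2}\Big(1-\frac{2g}r+CT^4R^{-4/3}\Big)\le\frac{j^2}{(r+g-1/b)^2}=E.
\qedhere
\]
\end{proof}

\section{The penalized problem}\label{secpen}

The choice of $t$ in \eqref{param} makes $r=R$ the minimizer of $tj^2r^{-2}+|B_r|$. We denote the minimum by
\[
\mathcal E=tE+|B_R|=\Big(1+\frac d2\Big)|B_R|.
\]
By scaling, the Faber--Krahn inequality takes the penalized form
\begin{equation}\label{FK}
\int|\nabla\psi|^2+|\{\psi>0\}|\ge\mathcal E\Big(\frac1t\int\psi^2\Big)^{\frac d{d+2}}
\qquad\text{for }0\le\psi\in H^1(\R^d).
\end{equation}

We shall also use the Krahn--Szeg\H o inequality (see \cite{Hen}) and the stability theorem of Allen, Kriventsov and Neumayer \cite{AKN}, which we state together.

\begin{thm}\label{stab}
Let $G\subset\R^d$ be a bounded open set with $|G|=|B_1|$. Then $\lambda_2(G)\ge2^{2/d}j^2$, and there is a unit ball $B$ such that
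\[
|G\triangle B|^2+\int|u_G-u_B|^2\le C(d)\big(\lambda_1(G)-j^2\big).
\]
Here $\lambda_1,\lambda_2$ are the first two Dirichlet eigenvalues, and $u_G,u_B$ are nonnegative first eigenfunctions, normalized in $L^2$ and extended by zero.
\end{thm}

We first locate the hole with a rough precision. Let $b_1$ be the largest multiple of $b$ not exceeding $R^{1/(d+3)}$, and let $\eta=1/b_1$. Consider the cubes of a grid of side $b_1$ which meet $2\Lambda$, and divide each of them into cubes of side $b$. Let $G_1$ be the union of the vacant large cubes and $G_2\supset G_1$ the union of the vacant small ones. Set $\Theta=(1-\eta)(|G_1|+|G_2|)/2$.

Distinguishing whether it is vacant or not, we see that each large cube contributes to $\EE e^\Theta$ a factor at most
\[
e^{-\eta b_1^d}+\big(1+e^{-b^d/2}\big)^{(b_1/b)^d}.
\]
By \eqref{range} there are at most $b^C$ small cubes, so $\EE e^\Theta\le2$. Consequently the event
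\[
\mathcal T=\{t\lambda+\Theta\le\mathcal E+\eta R^d\}
\]
satisfies
\begin{equation}\label{atyp}
\EE[e^{-t\lambda};\mathcal T^c]\le2e^{-\mathcal E-\eta R^d}.
\end{equation}
On $\mathcal T$ we let $\varphi\ge0$ be a first eigenfunction of $\Lambda\setminus O(\omega)$ with $\int\varphi^2=t$, extended by zero. Thus $\int|\nabla\varphi|^2=t\lambda\le CR^d$.

\begin{lem}\label{locate}
On $\mathcal T$ there is $x_0\in\Z^d$, with $B_{2R}(x_0)\subset2\Lambda$, such that the set $G=\{\varphi>\sqrt R\}$ satisfies
\begin{equation}\label{close}
|B_R(x_0)\setminus G|+|G_2\setminus B_R(x_0)|\le C\sqrt\eta\,R^d.
\end{equation}
Moreover,
\begin{equation}\label{top}
\int|\nabla(\varphi-S)_+|^2+|\{\varphi>S\}|\ge\mathcal E-2SP(B_R)-R^{d-1}/b.
\end{equation}
\end{lem}

\begin{proof}
Lemma \ref{poinc} gives
\[
\int_{G_1^c}\varphi^2\le Cb_1^{d+2}R^d\le C\eta R^{d+1},
\]
and in particular $|G\setminus G_1|\le C\eta R^d$. For $\sigma>0$ we have $\varphi^2-(\varphi-\sigma)_+^2\le\min\{\varphi^2,2\sigma\varphi\}$, so that
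\begin{equation}\label{mass}
t-\int(\varphi-\sigma)_+^2\le C\eta R^{d+1}+2\sigma\int_{G_1}\varphi.
\end{equation}
Here $\int_{G_1}\varphi\le(t|G_1|)^{1/2}\le CR^{d+1}$. Hence the function $\psi=(\varphi-\sqrt R)_+$ satisfies
\[
\int(\varphi-\psi)^2\le t-\int\psi^2\le C\eta t.
\]
By \eqref{FK} and the definition of $\mathcal T$,
\[
\mathcal E-C\eta R^d\le\int|\nabla\psi|^2+|G|\le\mathcal E+|G|-\frac{|G_1|+|G_2|}2+C\eta R^d.
\]
Since $|G\setminus G_1|\le C\eta R^d$ and $G_1\subset G_2$, we deduce that
\[
|G_2\triangle G|\le C\eta R^d,\qquad\int|\nabla\psi|^2+|G|\le\mathcal E+C\eta R^d.
\]

Define $r$ by $|B_r|=|G|$. The last inequality and the Faber--Krahn inequality give $|r-R|\le C\sqrt\eta R$. As $tj^2r^{-2}+|B_r|\ge\mathcal E$, the Rayleigh quotient of $\psi$ is at most $(1+C\eta)j^2/r^2$. We apply Theorem \ref{stab} to the open set $G/r$. The bound on $\lambda_2$ shows that $\psi/\|\psi\|_{L^2}$ is within $C\sqrt\eta$ of $u_G$ in $L^2$. The stability estimate then provides $x_0$, which we can round to a point of $\Z^d$, such that
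\[
|G\triangle B_R(x_0)|\le C\sqrt\eta R^d,\qquad\int|\varphi-\varphi_R(\cdot-x_0)|^2\le C\eta t.
\]
The ball $B_R(x_0)$ meets $\Lambda$, so $B_{2R}(x_0)\subset2\Lambda$, and \eqref{close} follows.

By \eqref{ball} and the Cauchy--Schwarz inequality, we now have $E\int_{G_1}\varphi\le P(B_R)+C\sqrt\eta R^{d-1}$. Write $\int(\varphi-S)_+^2=(1-\delta)t$. From \eqref{mass} we get
\[
tE\delta\le2SP(B_R)+CS\sqrt\eta R^{d-1},\qquad0\le\delta\le CS/R.
\]
Since $\frac d{d+2}\mathcal E=tE$, inequality \eqref{FK} bounds the left-hand side of \eqref{top} from below by $\mathcal E-tE\delta-CR^d\delta^2$. This proves \eqref{top} for $K$ large.
\end{proof}

We can now prove the counterpart of Proposition \ref{upper}.

\begin{prop}\label{lower}
If \eqref{range} holds, then $\log\EE e^{-t\lambda}\le-\mathcal E+(\tau_b+C/b)P(B_R)$.
\end{prop}

\begin{proof}
By \eqref{atyp} and \eqref{trivial}, it is enough to estimate the expectation on $\mathcal T$.

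\medskip
\noindent{\em Step 1. Reduction to a local functional.}
Let $\V=\{x:\ \dist(x,\omega)>2H\}$. We cover $\V^c$ by the cubes of a grid of side $H$ which meet it, and apply Lemma \ref{poinc} in the concentric cubes of side $5H$. This gives
\begin{equation}\label{void}
\int_{\V^c}u^2\le CH^{d+2}\int|\nabla u|^2
\end{equation}
for every $u\in H^1(\R^d)$ vanishing on $O(\omega)$. Taking $u=\min\{\varphi,S\}$, we obtain
\[
|\{\varphi>S\}\setminus\V|\le\eps\int|\nabla u|^2,\qquad\text{where }\eps=\frac{CH^{d+2}}{S^2}=\frac C{HS}.
\]
Let $w=\sqrt{1-\eps}\,u$ and $\Sigma=\{\varphi>S\}\cap\V$. Since $t\lambda=\int|\nabla u|^2+\int|\nabla(\varphi-S)_+|^2$, inequality \eqref{top} yields
\begin{equation}\label{local}
-t\lambda\le-\mathcal E+2SP(B_R)+\frac{R^{d-1}}b+\int\big(\one_\Sigma-|\nabla w|^2\big).
\end{equation}
Taking $u=\varphi$ in \eqref{void}, we also find $|G\setminus\V|\le CH^{d+2}R^{d-1}$. For $K$ large we have $S\le\sqrt R$, and \eqref{close} gives
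\begin{equation}\label{plateau}
|B_R(x_0)\setminus\Sigma|\le C\sqrt\eta R^d.
\end{equation}

\medskip
\noindent{\em Step 2. Decomposition into columns.}
Let $\theta=1/(bS)$, and let $L$ be the least multiple of $b$ larger than $2\theta R$. On each facet of $x_0+(1-\theta)R\Pi_\theta$ we fix a grid of $(d-1)$-dimensional cubes of side $\ell$. On each cube contained in the facet we erect an outward \emph{column} of length $L$, with depth $z\in(0,L)$ measured from the facet. The columns are disjoint and depend only on $x_0$. Their parts $\{z<\theta R/2\}$ lie inside $B_R(x_0)$, and their parts $\{z>\theta R\}$ lie outside.

We say that a column is \emph{good} if it has the following two properties:
\begin{itemize}
\item[(a)] $\Sigma$ covers at least a fraction $1-\theta$ of its part $\{z<\theta R/2\}$;
\item[(b)] it contains a point of $\omega$ with $\theta R<z<L-H$.
\end{itemize}
A column which violates (a) meets $B_R(x_0)\setminus\Sigma$ in volume at least $\theta^2RA/2$. A column which violates (b) meets $G_2\setminus B_R(x_0)$ in volume at least $c\theta RA$. By \eqref{close} and \eqref{plateau}, the bases of these columns have total area at most $C\sqrt\eta\,\theta^{-2}R^{d-1}$. The part of the facets not covered by any column has area at most $C\ell R^{d-2}/\theta$. For $K$ large, the number $n_0$ of good columns therefore satisfies
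\begin{equation}\label{area}
|n_0A-P(B_R)|\le C\theta R^{d-1}.
\end{equation}

\medskip
\noindent{\em Step 3. Removal of the vacant slices.}
Consider a good column. By (a) there is $z_1<\theta R/2$ such that the section $\{z=z_1\}$ meets $\Sigma$ and
\[
\int_{\{z=z_1\}}w\ge(1-\theta)\sqrt{1-\eps}\,SA\ge(S-C/b)A.
\]
Since $\Sigma\subset\V$, the part $\{|z-z_1|\le H\}$ of the column is vacant. By (b), the column contains a first point of $\omega$ deeper than $z_1$, at some depth $z_2<L-H$. Let $k$ and $h$ be obtained by rounding $z_1$ and $z_2$ down to multiples of $b$. Then the part $\{k<z<h\}$ is vacant, and $h-T\ge z_1$.

The part $\{h-T<z<h+H\}$ is a copy of the cell $\mathcal C$ in which the event $\mathcal O$ occurs. It lies within distance $2H$ of a point of $\omega$, so it does not meet $\Sigma$. Denote by $Y_h$ the corresponding variable $Y$, which depends only on the points of the column with $h<z<h+H$. By definition,
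\[
\int_{\{h-T<z<h+H\}}\big(\one_\Sigma-|\nabla w|^2\big)\le Y_h+AT-2\int_{\{z=h-T\}}w.
\]
As $\nabla w=0$ a.e.\ on $\Sigma$, we have $\one_\Sigma-|\nabla w|^2\le1+2\partial_zw$ a.e. We use this inequality for $z_1<z<h-T$, and the trivial bound $1$ for $k<z<z_1$. Summing up, we obtain
\begin{equation}\label{column}
\int_{\{k<z<h+H\}}\big(\one_\Sigma-|\nabla w|^2\big)\le A(h-k)+Y_h-(2S-C/b)A.
\end{equation}
The term $A(h-k)$ will be cancelled by the probability that $\{k<z<h\}$ is vacant.

\medskip
\noindent{\em Step 4. The remaining region.}
Elsewhere we bound the integrand in \eqref{local} by $\one_{\V\cap\Lambda}$, and we form rows as follows. Each column which is not good, and each of the two remaining pieces of a good column, gives a row consisting of its layers of height $b$, followed by $\emptyset$.

To treat the complement of the columns, we fix a grid of closed cubes of side $\ell$, parallel to the axes. Call a cube \emph{free} if it does not meet the closure of the union of the columns, and \emph{cut} if it meets the boundary of this closure. That boundary lies within distance $C\ell$ of the boundaries of at most $C\theta^{1-d}$ convex prisms of diameter $C\theta R$. Hence there are at most $CR^{d-1}/A$ cut cubes. The part of a cut cube outside the columns, followed by $\emptyset$, forms a row. Finally, each maximal string of free cubes meeting $\Lambda$, consecutive in the first coordinate direction, forms a row. It is followed by the next cube if that cube is free, and by $\emptyset$ if that cube is cut.

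All these rows are disjoint from each other and from the regions considered in \eqref{column}. If a set of a row meets $\V$, then this set and its successor are vacant. The integral in \eqref{local} over the remaining region is thus at most the total weight $X$ of the rows. At most $CR^{d-1}/A$ rows end with $\emptyset$. All the other sets which enter the product in Lemma \ref{rows} have volume at least $A$, and there are at most $b^C$ of them. For any fixed arrangement of the rows we therefore have
\begin{equation}\label{rest}
\log\EE e^X\le C\,\frac{R^{d-1}}A\log R.
\end{equation}

\medskip
\noindent{\em Step 5. Conclusion.}
We sum over the possible choices of $x_0$, of the set of good columns, and of the pair $(k,h)$ in each good column. The logarithm of the number of choices is bounded by the right-hand side of \eqref{rest}, which is at most $R^{d-1}/b$.

Fix one choice, and bound $e^{-t\lambda}$ by means of \eqref{local}, \eqref{column} and Step 4. Of the conditions on $\omega$ we retain only that, in each selected column, $\{k<z<h\}$ is vacant and $\mathcal O$ occurs. The resulting factors depend on disjoint regions, so they are independent. By Proposition \ref{cell} and the rotation invariance of the model, each selected column contributes at most
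\[
e^{-A(h-k)}\,e^{A(h-k)}\,e^{-(2S-C/b)A}\,\EE[e^Y;\mathcal O]\le e^{(\tau_b-2S+C/b)A}.
\]
Since $|\tau_b|\le S$ and $S\theta=1/b$, estimate \eqref{area} shows that the product of these contributions is at most $\exp\big((\tau_b-2S+C/b)P(B_R)\big)$. The term $2SP(B_R)$ cancels with the one in \eqref{local}, and the proposition follows.
\end{proof}

\section{Existence of the surface term}\label{secmain}

We recall some standard facts (see \cite{PF,Sz}). Let $\lambda(U)$ be the first Dirichlet eigenvalue of $U\setminus O(\omega)$. By Dirichlet bracketing, every cube $U$ satisfies
\begin{equation}\label{brack}
\PP(\lambda(U)\le E)\le|U|\,N(E).
\end{equation}
The Laplace transform of $\mathrm dN$ at time $t+1$ is $\EE\,p^\omega_{t+1}(0,0)$, where $p^\omega$ is the Dirichlet heat kernel of $\R^d\setminus O(\omega)$. Since $p_1^\omega\le1$, the semigroup property gives
\begin{equation}\label{laplace}
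N(E)\le e^{(t+1)E}Z(t).
\end{equation}
Finally, we may average the starting point of the Brownian motion over the unit cube. The paths which leave $\Lambda$ before time $t$ have probability at most $Ce^{-ct}$, and the spectral theorem applies to the others. Hence
\begin{equation}\label{spectral}
Z(t)\le|\Lambda|^{1/2}\,\EE e^{-t\lambda}+Ce^{-ct}.
\end{equation}

\begin{thm}\label{main}
Let $d\ge2$ and $a>0$. The limit $\tau=\lim_{b\to\infty}\tau_b$ exists and is finite. There is $\kappa=\kappa(d)\in(0,1/2]$ such that, with $E$ and $t$ given by \eqref{param}, as $R\to\infty$,
\begin{align*}
f(R)&=|B_R|-\tau P(B_R)+O(R^{d-1-\kappa}),\\
\log N(E)&=-|B_R|+\tau P(B_R)+O(R^{d-1-\kappa}),\\
\log\mathbf E\,e^{-|W_t|}&=-\Big(1+\frac d2\Big)|B_R|+\tau P(B_R)+O(R^{d-1-\kappa}).
\end{align*}
\end{thm}

\begin{proof}
By \eqref{brack}, \eqref{laplace} and \eqref{spectral}, each of the four quantities
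\[
-f(R),\qquad\log N(E),\qquad tE+\log Z(t),\qquad tE+\log\big(\EE e^{-t\lambda}+e^{-ct}\big)
\]
is at most the next one plus $C\log R$. Proposition \ref{upper} bounds the first from below. Proposition \ref{lower} bounds the last from above, since $t$ is of order $R^{d+2}$. Under \eqref{range}, all four are therefore equal to
\[
-|B_R|+\big(\tau_b+O(1/b)\big)P(B_R).
\]
If $b\le b'\le b^2$, the radius $R=b^{2K}$ satisfies \eqref{range} for both $b$ and $b'$. Hence $|\tau_b-\tau_{b'}|\le C/b$. Iterating along $b,b^2,b^4,\dots$, we see that $\tau_b$ has a finite limit $\tau$, and that $|\tau_b-\tau|\le C/b$. For a given large $R$ we take $b=\lfloor R^{1/K}\rfloor$, which proves the result with $\kappa=1/K$.
\end{proof}

\subsection{The ground state in a large box.}

Let $\lambda_L=\lambda((-L/2,L/2)^d)$, and define $R_L$ by $|B_{R_L}|=d\log L$. It is known that $\lambda_L\sim j^2/R_L^2$ almost surely \cite{Sz}. The next result shows that $\tau$ is the correction to the effective radius of the best hole.

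\begin{cor}
Almost surely, as $L\to\infty$,
\[
\frac j{\sqrt{\lambda_L}}=R_L+\tau+O(R_L^{-\kappa}).
\]
\end{cor}

\begin{proof}
Let $R_\pm=R_L+\tau\pm C_0R_L^{-\kappa}$, with $C_0$ large. By \eqref{brack} and Theorem \ref{main},
\[
\PP(\lambda_L\le j^2/R_+^2)\le\exp(-R_L^{d-1-\kappa}).
\]
Let $t_-$ be associated with $R_-$ by \eqref{param}. The cube of side $L$ contains $\lfloor L/(2t_-)\rfloor^d$ cubes of side $t_-$ at mutual distances larger than $2a$. By independence and Theorem \ref{main},
\[
\PP(\lambda_L>j^2/R_-^2)\le\exp\big(-\lfloor L/(2t_-)\rfloor^de^{-f(R_-)}\big)\le\exp(-R_L^{d-1-\kappa}).
\]
These bounds are summable along $L=2^k$, so the Borel--Cantelli lemma applies. We conclude because $\lambda_L$ is monotone in $L$ and $R_{2L}-R_L=O(R_L^{1-d})$.
\end{proof}

\subsection{Dependence on the size of the obstacles.}

We end by showing that the surface term is present for all radii $a$, with at most one exception.

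\begin{prop}
The function $a\mapsto\tau(a)+a$ is nonnegative and nonincreasing, and it tends to $+\infty$ as $a\to0$. In particular $\tau$ is strictly decreasing, and there is $a_c\in(0,\infty)$ such that $\tau>0$ for $a<a_c$ and $\tau<0$ for $a>a_c$.
\end{prop}

\begin{proof}
Nonnegativity follows from \eqref{trivial}.

Let $a<a'$, let $W_t$ and $W_t'$ be the corresponding sausages, and fix $\eps\in(0,1)$. By \eqref{first} and scaling, for every $\delta>0$,
\[
\log\mathbf E\big[e^{-|W_t|};\,|W_t|\le(1-\eps)|B_R|\big]\le\delta(1-\eps)|B_R|-(1+\delta)^{\frac2{d+2}}\mathcal E+o(R^d).
\]
Since $\frac2{d+2}\mathcal E=|B_R|$, for small $\delta$ the right-hand side is at most $-\mathcal E-c_\eps R^d$, with $c_\eps>0$. On the complementary event, the Brunn--Minkowski inequality gives
\[
|W_t'|\ge|W_t|+(1-\eps)(a'-a)P(B_R).
\]
Theorem \ref{main} then yields $\tau(a')\le\tau(a)-(1-\eps)(a'-a)$, and we let $\eps\to0$.

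Since $d\ge2$, for $a<1/2$ there are functions $\xi_a\in H_0^1(B_1)$ with $0\le\x i_a\le1$, equal to $1$ on $B_a$, and such that $\|\xi_a\|_{H^1}\to0$ as $a\to0$. Fix $h>3$, take $Q'=Q$ in Definition \ref{tile} and write $z'=z+T$. Let $\G$ be the event that $\{z'\le2\}$ is vacant and that $\{z'\le h+1\}$ contains at most $2(h+1)A$ points, none of them within distance $2$ of the lateral boundary. Then
\[
\log\PP(\G)\ge-2A-C(d)h\ell^{d-2}-\log2.
\]
For $\omega\in\G$, the functions
\[
\phi_\omega(x)=(h-z')_+\Big(1-\max_{y\in\omega}\xi_a(x-y)\Big)
\]
satisfy $\|\nabla\phi_\omega\|_{L^2}\le(hA)^{1/2}+C(d)(h^3A)^{1/2}\|\xi_a\|_{H^1}$. If $a$ is small in terms of $h$, they form a tile with $m=h$ and $g=h-1$. Letting $b\to\infty$ we get $\tau(a)\ge h-3$, and $h$ is arbitrary.
\end{proof}

\begin{rem}
For a Poisson process of intensity $\nu$, scaling gives
\[
\log N(j^2/R^2)=-\nu|B_R|+\nu^{\frac{d-1}d}\,\tau\big(a\nu^{1/d}\big)P(B_R)+O(R^{d-1-\kappa}).
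\]
We have not tried to optimize $\kappa$, and we have no closed formula for $\tau$.
\end{rem}

\begin{rem}
The spherical shape of the obstacles is used to reflect the tiles and to rotate the cells. For other shapes, and for the range of the random walk on $\Z^d$, we expect a similar expansion with a surface density depending on the normal. Our proof does not cover those cases.
\end{rem}

\end{document}
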